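\documentclass[12pt,reqno]{amsart}
\usepackage{fullpage,amsmath,amssymb,hyperref}

\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\newcommand{\F}{\mathbb F}
\newcommand{\K}{\mathcal K}
\newcommand{\Opt}{\mathrm{OPT}}
\newcommand{\SDP}{\mathrm{SDP}}
\newcommand{\sign}{\mathrm{sign}}
\newcommand{\Enc}{\mathrm{Enc}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\eqdef}{\stackrel{\mathrm{def}}{=}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\renewcommand{\setminus}{\smallsetminus}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Beating the little Grothendieck constant takes nearly exponential time}
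\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a positive semidefinite $N\times N$ matrix $(a_{ij})$, the maximum of $\sum_{i,j}a_{ij}x_ix_j$ over $x\in\{-1,1\}^N$ can be approximated in polynomial time within the little Grothendieck constant $\pi/2$. We show that every smaller factor is essentially as expensive as exhaustive search. For each $\e>0$ we reduce 3SAT with $n$ clauses to approximation within $\pi/2-\e$ of an instance with $N\le n(\log n)^{O(1)}$. Hence, unless 3SAT can be solved in time $2^{n^{1-\Omega(1)}}$, the running time jumps at $\pi/2$ from polynomial to $2^{N^{1-o(1)}}$. We locate the same jump exactly when the variables range over any compact symmetric subset of $\R^d$. For general matrices, and for the Cut Norm, we obtain this lower bound for all factors below $6\pi/11=1.7135\ldots$, which is within four percent of the Grothendieck constant. Reductions through Unique Games cannot give such bounds, because Unique Games has a subexponential algorithm. Our main theorem supplies a replacement: it is nearly exponentially hard to distinguish a subspace that almost contains a labeling from a subspace all of whose vectors are spread out.
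\end{abstract}

\maketitle

\section{Introduction}

For a real $N\times N$ matrix $A=(a_{ij})$ write
$$
\Opt(A)\eqdef\max_{x,y\in\{-1,1\}^N}\sum_{i,j=1}^Na_{ij}x_iy_j,
\qquad
\SDP(A)\eqdef\max_{x_i,y_j\in S^{2N-1}}\sum_{i,j=1}^Na_{ij}\langle x_i,y_j\rangle .
$$
Grothendieck~\cite{Gro53} proved that the ratio $\SDP(A)/\Opt(A)$ is bounded. Its supremum is the Grothendieck constant $K_G$. Krivine~\cite{Kri77} showed that $K_G\le \pi/(2\log(1+\sqrt2))$, and Braverman, Makarychev, Makarychev and Naor~\cite{BMMN} showed that this inequality is strict, by rounding with a partition of the plane. Rounding schemes of their type approach $K_G$~\cite{NR14}, and it is now known that $1.773\le K_G\le 1.7799$~\cite{HJM26}. Over positive semidefinite matrices the supremum of the ratio is $\pi/2$~\cite{Gro53,Rie74,Nes98}. This number is called the little Grothendieck constant.

One of the main reasons for studying these constants is algorithmic; see~\cite{AN06,KN12} and~\cite[Sec.~2]{BMMN}. The number $\SDP(A)$ can be computed to any precision in polynomial time, while computing $\Opt(A)$ is equivalent to computing the Cut Norm. Moreover, both constants are thresholds for polynomial time. Beating $\pi/2$ on positive semidefinite matrices is NP-hard by a theorem of Bri\"et, Regev and Saket~\cite{BRS}. Beating $K_G$ in general is Unique Games hard by a theorem of Raghavendra and Steurer~\cite{RS09}, and a proof of the Unique Games Conjecture has recently been announced~\cite{OAI}.

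These theorems do not say how much it costs to cross the threshold. To exclude the factor $\pi/2-\e$ or $K_G-\e$, they turn a formula with $n$ clauses into a matrix of order $n^{C(\e)}$, where $C(\e)\to\infty$ as $\e\to0$. They therefore leave open the possibility that for every $\delta>0$ some algorithm running in time $2^{N^\delta}$ beats the semidefinite program by a constant. For Unique Games itself a subexponential algorithm was found by Arora, Barak and Steurer~\cite{ABS}, who raised the question of which Unique Games hard problems admit such algorithms. We settle this question for the little Grothendieck problem, under the usual assumption on 3SAT.

\begin{theorem}\label{thm:psd}
For every $\e>0$ there are $C\in\N$ and a deterministic polynomial time algorithm that maps a 3CNF formula with $n\ge 3$ clauses to a rational positive semidefinite matrix $A$ of order $N\le n(\log n)^C$, such that $\Opt(A)\ge1-\e$ if the formula is satisfiable, and $\Opt(A)\le\frac2\pi+\e$ otherwise.
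\end{theorem}

Without positivity the gap is larger.

\begin{theorem}\label{thm:general}
If $A$ is not required to be positive semidefinite, then Theorem~\ref{thm:psd} holds with $\frac{11}{6\pi}$ in place of $\frac2\pi$.
\end{theorem}

The Cut Norm of a matrix is the largest absolute value of the sum of the entries of a submatrix. The Cut Norm of $\left(\begin{smallmatrix}A&-A\\-A&A\end{smallmatrix}\right)$ equals $\Opt(A)$, so the two theorems have the following consequence. Factors that are polynomial in the length of the input are suppressed.

\begin{corollary}\label{cor:time}
Assume that for no $\delta>0$ can 3SAT with $n$ clauses be solved in time $2^{O(n^{1-\delta})}$. Then for no $\e,\delta>0$ is there an algorithm that runs in time $2^{O(N^{1-\delta})}$ and
\begin{enumerate}
\item approximates $\Opt(A)$ within the factor $\frac\pi2-\e$ for all positive semidefinite $A$, or
\item approximates $\Opt(A)$, or the Cut Norm, within the factor $\frac{6\pi}{11}-\e$ for all $A$.
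\end{enumerate}
\end{corollary}

The assumption is weaker than the Exponential Time Hypothesis, which we do not use; see~\cite{MIT} for a recent discussion of assumptions of this kind. Assertion (1) is sharp both in the factor and in the exponent, since the factor $\pi/2$ is available in polynomial time and the exact answer in time $2^N$.

\begin{remark}
We do not reach $K_G$ in assertion (2), and we obtain no new bound on its value. The factors between $6\pi/11$ and $K_G$ remain open; see Section~\ref{sec:future}. The number $6\pi/11$ comes from a one dimensional inequality of Saha, Li, Xue, Chaudhuri, Klivans, Kothari and Meka~\cite{SLX}, whose proof is computer assisted. Theorem~\ref{thm:psd} does not depend on that inequality.
\end{remark}

\subsection{The Unique Games barrier}
The thresholds in question were first identified by reductions from Unique Games~\cite{KN09,RS09,BOV,KN13}. By~\cite{ABS}, Unique Games on $N$ vertices with completeness $1-\e$ can be approximated in time $\exp(N^{\e^{\Omega(1)}})$. Under the assumption of Corollary~\ref{cor:time}, a reduction from 3SAT that passes through such games must therefore increase the size by a power that tends to infinity as $\e\to0$.

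The NP-hardness proofs of~\cite{GRSW,BRS,BLT} start instead from smooth Label Cover. They need a smoothness parameter that is small compared with the reciprocal of the size of the fibers of the projections. This is arranged by parallel repetition, again with an unbounded exponent. Label Cover instances of nearly linear size and small soundness were constructed by Moshkovitz and Raz~\cite{MR} and by Bafna, Minzer and Vyas~\cite{BMV}, but they are not known to be smooth in this strong sense. Our reduction starts from the instances of~\cite{BMV}. In place of smoothness it uses the fact that they live on a high dimensional expander.

\section{Labelings in a subspace and algorithmic implications}\label{sec:subspace}

Let $\Omega$ be a finite probability space and let $R\in\N$. For $w:\Omega\to\R^R$ write $\|w\|=(\E|w(\omega)|^2)^{1/2}$, where $|\cdot|$ is the Euclidean norm.

\begin{definition}[Signed labeling]
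A function $w:\Omega\to\R^R$ is a signed labeling if each of its values is a standard basis vector or the negative of one.
\end{definition}

The following theorem is our main result.

\begin{theorem}\label{thm:main}
For every $\e\in(0,1)$ there are $R,C\in\N$ and a deterministic polynomial time algorithm that maps a 3CNF formula with $n\ge3$ clauses to a probability space $\Omega$ with rational weights and $|\Omega|\le n(\log n)^C$, and to a rational basis of a subspace $E\subseteq L_2(\Omega;\R^R)$, with the following properties.
\begin{enumerate}
\item If the formula is satisfiable, then some signed labeling is within distance $\e$ of $E$.
\item If the formula is not satisfiable, then every $w\in E$ with $\|w\|\le1$ satisfies
$$\Pr\big[\|w(\omega)\|_\infty\ge\e\big]\le\e.$$
\end{enumerate}
\end{theorem}

Thus the quadratic form of the orthogonal projection $P_E$ is close to $1$ on some signed labeling in the first case, and close to $0$ on all of them in the second. A unique game asks the same kind of question about an operator that averages permutations of the coordinates. The theorem shows that, for the running time, the difference between these two classes of contractions is decisive.

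We next deduce a vector valued form of Theorem~\ref{thm:psd}. The passage from a subspace of this kind to a matrix follows~\cite{GRSW,BRS}. Let $\K=-\K\subseteq\R^d$ be compact, with $\max_{b\in\K}|b|=1$, and let $h_\K(x)=\max_{b\in\K}\langle b,x\rangle$. Put
$$
\Opt_\K(A)\eqdef\max_{b_1,\ldots,b_N\in\K}\sum_{i,j=1}^Na_{ij}\langle b_i,b_j\rangle,
\qquad
c(\K)\eqdef\max_{\|W\|_{\mathrm{HS}}=1}\big(\E\, h_\K(WG)\big)^2,
$$
where $W$ is a $d\times d$ matrix and $G$ is a standard Gaussian vector in $\R^d$.

For positive semidefinite $A$ it is known that
\begin{equation}\label{eq:algorithm}
c(\K)\,\SDP(A)\le\Opt_\K(A)\le\SDP(A);
\end{equation}
compare~\cite{BOV,KN13}. Here is the argument. By positivity, $\SDP(A)$ is attained with $y_i=x_i$. Take an optimal $W$, let $\psi(g)\in\K$ maximize $\langle\cdot,Wg\rangle$, and put $b_i=\psi(\Gamma x_i)$ for a standard Gaussian matrix $\Gamma$ with $d$ rows. The Hermite expansion of $\psi$ shows that $\E\langle b_i,b_j\rangle$ is a power series in $\langle x_i,x_j\rangle$ with nonnegative coefficients, and that its linear coefficient is at least $c(\K)$. The Schur product theorem gives the first inequality in~\eqref{eq:algorithm}. The second holds because $\K$ lies in the unit ball.

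\begin{theorem}\label{thm:body}
For every $\K$ as above, Theorem~\ref{thm:psd} holds with $\Opt_\K$ in place of $\Opt$ and $c(\K)$ in place of $\frac2\pi$.
\end{theorem}

Theorem~\ref{thm:psd} is the case $\K=\{-1,1\}$, since then $c(\K)=2/\pi$, and $\Opt_\K=\Opt$ on positive semidefinite matrices. The case $\K=S^{d-1}$ is the rank constrained problem of~\cite{BOV}, for which $c(\K)=\frac2d\,\Gamma(\frac{d+1}2)^2/\Gamma(\frac d2)^2$.

\begin{proof}[Proof of Theorem~\ref{thm:body} assuming Theorem~\ref{thm:main}]
Apply Theorem~\ref{thm:main} with a small $\e$. Below, $o(1)$ refers to $\e\to0$. Give $Q=\{-1,1\}^R$ the uniform measure. For $f:\Omega\times Q\to\R$ let $f^{(1)}(\omega)=\E_x[f(\omega,x)x]\in\R^R$, and define
\begin{equation}\label{eq:Pi}
\Pi f(\omega,x)\eqdef\big\langle (P_Ef^{(1)})(\omega),x\big\rangle .
\end{equation}
This is the orthogonal projection of $L_2(\Omega\times Q)$ onto the functions $\langle w(\omega),x\rangle$ with $w\in E$. Let $A$ be the matrix of the form $\langle\Pi f,g\rangle$, indexed by $\Omega\times Q$. It is rational and positive semidefinite, its order is $2^R|\Omega|$, and it can be computed in polynomial time. We have $\Opt_\K(A)=\max\sum_{l=1}^d\|\Pi f_l\|^2$, the maximum being over $f=(f_1,\ldots,f_d):\Omega\times Q\to\K$.

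If $w^*$ is a signed labeling within distance $\e$ of $E$, then $f^*=\langle w^*(\omega),x\rangle$ takes values in $\{-1,1\}$ and $\|\Pi f^*\|^2\ge1-\e^2$. Multiplying $f^*$ by a unit vector of $\K$ gives $\Opt_\K(A)\ge1-\e^2$.

Suppose that the formula is not satisfiable, and fix $f$. Let $W=W(\omega)$ be the $d\times R$ matrix with rows $(P_Ef_l^{(1)})(\omega)$. Then
\begin{equation}\label{eq:bracket}
\sum_{l=1}^d\|\Pi f_l\|^2=\sum_{l=1}^d\big(2\langle f_l,\Pi f_l\rangle-\|\Pi f_l\|^2\big)
\le\E_\omega\Big[2\,\E_xh_\K(Wx)-\|W\|_{\mathrm{HS}}^2\Big].
\end{equation}
The bracket is at most $2\|W\|_{\mathrm{HS}}-\|W\|_{\mathrm{HS}}^2$. So it never exceeds $1$, and it is negative if $\|W\|_{\mathrm{HS}}>2$. Outside an event of probability $d\e$ all entries of $W$ are smaller than $\e$ in absolute value. If this holds and $\|W\|_{\mathrm{HS}}\le2$, then the central limit theorem shows that the bracket is at most $2\sqrt{c(\K)}\|W\|_{\mathrm{HS}}-\|W\|_{\mathrm{HS}}^2+o(1)$, uniformly in $R$. Hence~\eqref{eq:bracket} is at most $c(\K)+o(1)$.
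\end{proof}

Let us describe informally how Theorem~\ref{thm:main} is proved. We express the formula by homogeneous linear equations that are to be solved in signs. A point of $\Omega$ names $m$ variables $v_1,\ldots,v_m$, and its intended label is the list of their values. The subspace is, to a first approximation, a tensor power of the space of real solutions. We can afford only about $n$ tuples, so the variables of a tuple are close to each other, and then there is a simple way to cheat. Order all variables at random, call the first variable of a tuple its leader, and answer according to an assignment that is correct near the leader. This labeling has a large projection on the tensor power, whether or not a global solution exists.

To remove such labelings we hide $v_1,\ldots,v_m$ among many auxiliary variables $u_1,\ldots,u_k$. Each $u_j$ carries a random amplitude $\xi_j$, and the intended label is multiplied by a sign that is almost a multilinear polynomial of high degree in the amplitudes. The coefficients of an element of $E$ must be symmetric in the two kinds of variables, so a leader is nearly always auxiliary. An answer that depends on the leader $u_j$ is then proportional to $\xi_j$. We spread the variance of $\xi_j$ evenly over many scales, and consequently such an answer is rarely of order one. Section~\ref{sec:tail} makes this precise, Section~\ref{sec:proof} proves Theorem~\ref{thm:main}, and Section~\ref{sec:general} proves Theorem~\ref{thm:general}.

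\section{Directions for future research}\label{sec:future}

\begin{question}
Does Theorem~\ref{thm:general} hold with $1/K_G$ in place of $\frac{11}{6\pi}$?
\end{question}

The matrices of Theorem~\ref{thm:general} have the form $\Pi-\lambda\Pi_3$, where $\Pi_3$ extracts the part of degree three in $x$ separately for each $\omega$, and $\lambda=\frac12$. The pair of functions $\pm x_1x_2x_3$ gives such a form the value $\lambda$ for every formula. This limits the weight that can be put on any higher degree. To use an arbitrary Hermite multiplier, as in~\cite{RS09,HJM26}, one would want analogues of $E$ in all degrees that are compatible with products. We do not know how to construct them.

\begin{question}
Is there $\delta>0$ such that, under the assumption of Corollary~\ref{cor:time}, no algorithm running in time $2^{N^\delta}$ beats the Goemans--Williamson ratio for Max-Cut by a constant?
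\end{question}

Our matrices are normalized in the operator norm, whereas the matrix of a Max-Cut instance is normalized by the sum of the absolute values of its entries. Theorem~\ref{thm:main} therefore does not apply to this question.

\section{A tail estimate for polynomials on sparse samples}\label{sec:tail}

\begin{definition}\label{def:mixing}
A random sequence $(v_1,\ldots,v_t)$ of distinct elements of a finite set is $\gamma$-mixing if it is exchangeable and the following holds for every $j$, conditionally on every value of $(v_1,\ldots,v_{j-1})$. If the event $\mathcal A$ is determined by $v_j$ and the event $\mathcal B$ by $(v_{j+1},\ldots,v_t)$, then
\begin{equation}\label{eq:mixing}
\Pr[\mathcal A\cap\mathcal B]\le\Pr[\mathcal A]\Pr[\mathcal B]+\gamma\sqrt{\Pr[\mathcal A]\Pr[\mathcal B]}.
\end{equation}
\end{definition}

For $\Lambda\in\N$ let $\xi$ take each of the values $\pm2^l$, $l\in\{1,\ldots,\Lambda\}$, with probability $4^{-l}/(2\Lambda)$, and let it vanish otherwise. Then $\xi$ is symmetric and
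\begin{equation}\label{eq:xi}
\E\xi^2=1,\qquad \Pr[|\xi|\ge x]\le\frac{2}{\Lambda x^2}\quad\text{for all }x>0 .
\end{equation}
Throughout, $\xi_1,\ldots,\xi_k$ are independent copies of $\xi$ that are independent of all other random variables. We write $[k]=\{1,\ldots,k\}$, $\xi^J=\prod_{j\in J}\xi_j$, and $u_J=\{u_j:j\in J\}$. The following theorem says that for certain polynomials of small variance Chebyshev's inequality can be improved by an arbitrarily large factor.

\begin{theorem}\label{thm:tail}
For all $m,k,r,\Lambda\in\N$ and $s>0$ there are $\gamma,\lambda>0$ with the following property. Let $(v_1,\ldots,v_m,u_1,\ldots,u_k)$ be $\gamma$-mixing, let $I\subseteq[m]$, and let
$$
f=\sum_{J\subseteq[k],\ |J|\ge r}\xi^J\,y_J(v_I\cup u_J),
$$
where each $y_J$ is a real function on sets of size $|I|+|J|$. If $\E f^2\le\lambda$, then
$$
\Pr\big[|f|\ge2s\big]\le\left(\frac2\Lambda+\frac{2m}r\right)\frac{\E f^2}{s^2}.
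$$
\end{theorem}

The proof uses the fact that a rare event of the relevant kind is nearly always caused by a single entry of the sample. This is an elementary relative of Bourgain's theorem on coarse thresholds~\cite{Fri99} and of its versions for high dimensional expanders~\cite{BHKL,GLL}.

\begin{lemma}\label{lem:leader}
For all $t\in\N$ and $\kappa\in(0,1)$ there are $\gamma,\theta>0$ with the following property. Let $(v_1,\ldots,v_t)$ be $\gamma$-mixing and let $\mathcal F$ be a family of nonempty sets. Let $H$ be the event that $\{v_1,\ldots,v_t\}$ contains a member of $\mathcal F$. Let $H'\subseteq H$ be the event that, in addition, the members that it contains have no common element. If $\Pr[H]<\theta$, then $\Pr[H']\le\kappa\Pr[H]$.
\end{lemma}

\begin{proof}
Put $\zeta=\kappa/(2t)$, $\theta_j=\zeta^{t-j}$, $\theta=\theta_0$ and $\gamma=\zeta^{1+t/2}$. Consider the martingale $p_j=\Pr[H\mid v_1,\ldots,v_j]$. Let $H_j\subseteq H$ be the event that the sample contains a member of $\mathcal F$ that avoids $v_j$. On $H'$ all the $H_j$ occur. Also $p_0<\theta_0$, and $p_t=1=\theta_t$ on $H$. Therefore
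$$
H'\subseteq\bigcup_{j=1}^t\Big(\{p_{j-1}<\theta_{j-1}\}\cap\{p_j\ge\theta_j\}\cap H_j\Big).
$$
Condition on a value of $(v_1,\ldots,v_{j-1})$ for which $p_{j-1}<\theta_{j-1}$. The event $\{p_j\ge\theta_j\}$ is determined by $v_j$ and has probability at most $p_{j-1}/\theta_j$. The event $H_j$ is determined by the later entries and has probability at most $p_{j-1}$. By~\eqref{eq:mixing}, both occur with probability at most
$$
p_{j-1}\left(\frac{\theta_{j-1}}{\theta_j}+\frac\gamma{\sqrt{\theta_j}}\right)\le2\zeta p_{j-1}.
$$
Since $\E p_{j-1}=\Pr[H]$, summation over $j$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tail}]
Put $t=m+k$ and $h=s\,2^{-k(\Lambda+1)}$. Let $y'_J=y_J\mathbf 1_{\{|y_J|>h\}}$, and define $f'$ from the $y'_J$ as $f$ is defined from the $y_J$. Then $|f-f'|\le s$, so it suffices to bound $\Pr[|f'|\ge s]$. The monomials $\xi^J$ are orthonormal, whence
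$$
\E (f')^2\le\E f^2=\sum_J\E\,y_J(v_I\cup u_J)^2 .
$$
Let $\mathcal F$ be the union of the supports of the $y'_J$, and let $H,H'$ be as in Lemma~\ref{lem:leader}. By exchangeability and Markov's inequality, $\Pr[H]\le2^th^{-2}\E f^2$. Choose $\kappa\in(0,1)$ with $\kappa2^th^{-2}\le m/(rs^2)$, take $\gamma,\theta$ from Lemma~\ref{lem:leader}, and choose $\lambda<2^{-t}h^2\theta$. Then
\begin{equation}\label{eq:case1}
\Pr[H']\le\frac mr\cdot\frac{\E f^2}{s^2}.
\end{equation}

Outside $H$ we have $f'=0$. On $H\setminus H'$ let $v^*$ be the first element, in a fixed order of the ground set, that belongs to all the members of $\mathcal F$ contained in the sample. Note that $v^*$ depends only on the unordered sample.

Fix a sample for which $v^*=u_j$ for some $j$. Every $J$ that contributes to $f'$ contains $j$, so $f'=\xi_jg$, where $g$ is a function of the other amplitudes. By~\eqref{eq:xi} the conditional probability of $|f'|\ge s$ is at most $2\E_\xi g^2/(\Lambda s^2)=2\E_\xi(f')^2/(\Lambda s^2)$. Averaging gives
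\begin{equation}\label{eq:case2}
\Pr\big[|f'|\ge s,\ v^*\in u_{[k]}\big]\le\frac2\Lambda\cdot\frac{\E f^2}{s^2}.
\end{equation}

Finally, if $v^*$ is defined and $y'_J(v_I\cup u_J)\ne0$, then $v^*\in v_I\cup u_J$. A permutation of these $|I|+|J|$ entries preserves $v^*$, the value of $y'_J$, and the law of the sample. Hence
\begin{multline}\label{eq:case3}
\Pr\big[|f'|\ge s,\ v^*\in v_{[m]}\big]\le\frac1{s^2}\sum_J\E\Big[y'_J(v_I\cup u_J)^2\mathbf 1_{\{v^*\in v_I\}}\Big]\\
\le\frac1{s^2}\sum_J\frac{|I|}{|I|+|J|}\,\E\,y_J(v_I\cup u_J)^2\le\frac mr\cdot\frac{\E f^2}{s^2}.
\end{multline}
The theorem follows by adding \eqref{eq:case1}, \eqref{eq:case2} and~\eqref{eq:case3}.
\end{proof}

In the satisfiable case we shall need to know that polynomials of this form can be nearly Boolean.

\begin{lemma}\label{lem:boolean}
For all $r,\Lambda\in\N$ and $\e>0$ there are $k\in\N$, a function $\Psi:\R^k\to\{-1,1\}$, and a real polynomial $\Psi_0(\xi)=\sum_{|J|\ge r}c_J\xi^J$ such that $\|\Psi(\xi)-\Psi_0(\xi)\|_2\le\e$.
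\end{lemma}

\begin{proof}
Let $S_k=k^{-1/2}\sum_j\xi_j$. For fixed $\vartheta\in\R$, since $\xi$ is bounded,
$$
Q_\vartheta\eqdef e^{-\vartheta^2/2}\prod_{j=1}^k\left(1+\frac{i\vartheta\xi_j}{\sqrt k}\right)
=\exp\left(i\vartheta S_k+\frac{\vartheta^2}2\Big(\frac1k\sum_{j=1}^k\xi_j^2-1\Big)+O(k^{-1/2})\right).
$$
So $\|Q_\vartheta-e^{i\vartheta S_k}\|_2\to0$ as $k\to\infty$. The part of $Q_\vartheta$ of degree less than $r$ has squared norm at most $e^{-\vartheta^2}\sum_{j<r}\vartheta^{2j}/j!$, which tends to $0$ as $\vartheta\to\infty$.

Choose a finite sum $p(x)=\sum_{l\ge1}a_l\sin(lx)$ within $\e/4$ of $\sign(\sin x)$ in $L_2$ of the normalized measure on the circle. Let $G$ be a standard Gaussian. Fix $\vartheta$ so large that $\vartheta G$ modulo $2\pi$ has density at most $2$ with respect to this measure, and that for every $k$ the part of $\sum_la_l\Im Q_{l\vartheta}$ of degree less than $r$ has norm at most $\e/4$. Let $\Psi_0$ be the remaining part of this sum, and let $\Psi=\sign(\sin\vartheta S_k)$, where $\sign(0)=1$. By the central limit theorem, $\limsup_{k\to\infty}\|\Psi-\Psi_0\|_2\le\sqrt2\,\e/4+\e/4<\e$.
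\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

We may assume that $n$ is large in terms of $\e$, since formulas of bounded size can be decided directly.

\subsection{Results that will be used}
Let $X$ be a simplicial complex whose maximal faces have $D$ vertices and carry a probability measure. A random face of a given size is a uniformly random subset of that size of a random maximal face. The link of a face $U$ is obtained by conditioning the maximal face to contain $U$ and then deleting $U$. The graph of a link is the weighted graph given by its random faces of size two. Eigenvalues are those of the associated random walk.

The first result is the Label Cover instance of Bafna, Minzer and Vyas. The proof of their main theorem has three stages: a constraint satisfaction problem is embedded in the graph of a Chapman--Lubotzky complex, the gap is amplified by the direct product test of that complex, and the alphabet is reduced. We use the output of the second stage, in which the dimension of the complex may be any sufficiently large constant.

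\begin{theorem}[\cite{BMV}]\label{thm:BMV}
For every $\delta>0$ there is an integer $b\ge2$ such that for every sufficiently large $D$ there are $C\in\N$ and a polynomial time algorithm that produces the following from a 3CNF formula with $n$ clauses, $n$ being large.
\begin{enumerate}
\item A complex $X$ with at most $n(\log n)^C$ maximal faces, each with $D$ vertices and a rational weight. The graph of the link of each face of size at most $D-2$, including the empty face, has second largest eigenvalue at most $1/D$.
\item An integer $L\le(\log n)^C$. A label of a face is a map from its vertices to $\{0,1\}^L$.
\item For each face $F$ of size $b^2$, a circuit of size at most $(\log n)^C$ that accepts some of the labels of $F$.
\end{enumerate}
If the formula is satisfiable, then there is a map from the vertices of $X$ to $\{0,1\}^L$ whose restriction to each $F$ is accepted. If it is not, then for every assignment of labels $\ell_F$ and $\ell_B$ to the faces of sizes $b^2$ and $b$,
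\begin{equation}\label{eq:BMV}
\Pr\big[\ell_F\text{ is accepted and }\ell_F|_B=\ell_B\big]\le\delta ,
\end{equation}
where $F$ is a random face of size $b^2$ and $B$ is a uniformly random subset of $F$ of size $b$.
\end{theorem}

We call the faces of sizes $b$ and $b^2$ \emph{sites}, and the pairs $e=(B,F)$ in~\eqref{eq:BMV} \emph{edges}.

The second result is the bound on swap walks of Dikstein and Dinur; see also~\cite{AJT}.

\begin{theorem}[\cite{DD}]\label{thm:swap}
Suppose that in a complex all the nontrivial eigenvalues of the graphs of all links have absolute value at most $\sigma$. Split a random face of size $p+q$ uniformly at random into parts $U,U'$ of sizes $p,q$. Then the correlation of any function of $U$ with any function of $U'$ is at most $pq\sigma$.
\end{theorem}

The third is the existence of probabilistically checkable proofs of proximity.

\begin{theorem}[\cite{BGHSV,DR,Din07}]\label{thm:PCPP}
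For every $\eta>0$ there are $\rho_0>0$ and a polynomial time algorithm that turns a Boolean circuit into a 3CNF formula, in the input variables of the circuit and some additional variables, with the following properties. Every accepted input extends to a satisfying assignment. If an assignment violates less than a fraction $\rho_0$ of the clauses, then its input part differs from an accepted input in at most a fraction $\eta$ of the coordinates.
\end{theorem}

\subsection{Linear equations}
Let $\F$ be a field of characteristic two with $Lb^2\log n\le|\F|\le2Lb^2\log n$. For a label $\ell$ of a site, let $P_\ell$ be the polynomial of degree less than $Lb^2$ whose coefficients are the bits of $\ell$. The polynomials of two distinct labels of a site agree on at most $|\F|/\log n$ points. To each site $T$ we attach the set of variables $V_T=\{T\}\times\F\times\F$. We encode a label of $T$ by the concatenation of the Reed--Solomon and Hadamard codes:
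$$
\Enc(\ell)(T,\alpha,\beta)\eqdef(-1)^{\Tr(\beta P_\ell(\alpha))},
$$
where $\Tr:\F\to\F_2$ is the trace.

\begin{lemma}\label{lem:local}
For every $\eta\in(0,1)$ there is $\rho\in(0,\eta]$, depending only on $\eta$, for which the following holds. For each edge $e=(B,F)$ one can construct a set $W_e$ of $(\log n)^{O(1)}$ new variables and a rational subspace $L_e\subseteq\R^{V_e}$, where $V_e=V_B\cup V_F\cup W_e$, with two properties. Let $\mu_e$ be the average of the uniform measures on $V_B$, $V_F$ and $W_e$.
\begin{enumerate}
\item For every accepted label $\ell$ of $F$, some $z\in L_e\cap\{-1,1\}^{V_e}$ equals $\Enc(\ell|_T)$ on $V_T$ for $T\in\{B,F\}$.
\item Let $Y\in L_e$ and $a>0$ satisfy $\mu_e\big(\big||Y|-a\big|>a/10\big)<\rho$. Then there are an accepted label $\ell$ of $F$ and a sign $o$ such that, for $T\in\{B,F\}$, we have $o\,Y\,\Enc(\ell|_T)\ge9a/10$ on all but a fraction $5\eta$ of $V_T$.
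\end{enumerate}
\end{lemma}

\begin{proof}
A circuit of size $(\log n)^{O(1)}$ recognizes the pairs $(\Enc(\ell|_B),\Enc(\ell))$ with $\ell$ accepted. Apply Theorem~\ref{thm:PCPP} to it, and represent ``true'' by $1$ and ``false'' by $-1$. Replace each clause $l_1\vee l_2\vee l_3$ by the equation
\begin{equation}\label{eq:clause}
l_1+l_2+l_3=o_e+g+g',
\end{equation}
where $g,g'$ are new variables that belong to this clause only, and $o_e$ is a new variable common to all clauses. Let $W_e$ contain a separate variable for each of the six terms of each equation. Define $L_e$ by the equations~\eqref{eq:clause}, together with equations stating that all occurrences of a variable are equal, and that the occurrences of an input variable equal that variable of $V_B\cup V_F$. Taking $o_e=1$ gives (1), because the left side of~\eqref{eq:clause} is $-1$, $1$ or $3$ for a satisfied clause.

For (2), put $\rho=\min\{\eta,\rho_0/18\}$, and call a variable exceptional if $||Y|-a|>a/10$ there. Less than a fraction $18\rho\le\rho_0$ of the equations~\eqref{eq:clause} contain an exceptional variable. The vector $\sign(Y)$ satisfies each of the others with an error that is an integer of absolute value at most $6/10$, hence exactly. Let $o$ be its value at $o_e$. For such an equation the assignment $o\,\sign(Y)$ gives $l_1+l_2+l_3\ge-1$, so it satisfies the clause. By Theorem~\ref{thm:PCPP} there is an accepted $\ell$ such that $o\,\sign(Y)=\Enc(\ell|_T)$ on all but a fraction $2\eta$ of each $V_T$. The exceptional variables form a fraction at most $3\eta$ of $V_T$.
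\end{proof}

The sets $W_e$ are disjoint for distinct edges, while $V_T$ is shared by all the edges at $T$.

For $t\le D/(2b^2)$ we define a random \emph{sample of length $t$} as follows. Choose a maximal face of $X$, and in it choose disjoint subsets $F_1,\ldots,F_t$ of size $b^2$ uniformly at random. Independently for each $j$, choose a uniformly random $B_j\subseteq F_j$ of size $b$, put $e_j=(B_j,F_j)$, and choose a variable $v_j$ according to $\mu_{e_j}$. Any $j$ of the entries of a sample form a sample of length $j$.

\begin{lemma}\label{lem:sample}
A sample $(v_1,\ldots,v_t)$ is $\gamma$-mixing with $\gamma=2tb^4/D$.
\end{lemma}

\begin{proof}
The entries are distinct and exchangeable. The graph of the link of a face of size $p$ is an average of complete graphs on $D-p$ vertices, so its least eigenvalue is at least $-1/(D-p-1)$. Hence the complex formed by the faces of size at most $tb^2$, and each of its links, satisfies the hypothesis of Theorem~\ref{thm:swap} with $\sigma=2/D$.

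Say that a variable of $V_T$ is supported on $T$, and that a variable of $W_{(B,F)}$ is supported on $F$. Condition on $v_1,\ldots,v_{j-1}$, and let $U$ be the union of their supports. The conditional probability of disjoint faces $F_j,\ldots,F_t$ that avoid $U$ is proportional to the probability that a maximal face contains $U\cup F_j\cup\dots\cup F_t$. So these faces are sampled by the same procedure in the link of $U$. Moreover,
$$
v_j,\qquad F_j,\qquad F_{j+1}\cup\dots\cup F_t,\qquad(v_{j+1},\ldots,v_t)
$$
is a Markov chain. By Theorem~\ref{thm:swap}, the correlation of a function of its first term with a function of its last term is at most $b^2\cdot tb^2\cdot2/D$. For indicator functions this gives~\eqref{eq:mixing}.
\end{proof}

\subsection{The construction}
We choose the constants in the following order. Each depends only on $\e$.
\begin{enumerate}
\item Put $K=24/\e$. Choose $\eta>0$ with $\frac9{20}\e(1-5\eta)-\sqrt{5\eta K}\ge\frac25\e$, and take $\rho$ from Lemma~\ref{lem:local}.
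\item Choose an integer $m\ge12800/(\e^3\rho)$, and put $R=2^m$ and $s=\e^2/1000$.
\item Choose integers $\Lambda\ge4/s^4$ and $r\ge4m/s^4$, and take $k$ from Lemma~\ref{lem:boolean}.
\item Take $\gamma,\lambda$ from Theorem~\ref{thm:tail}, applied with $m-1$ in place of $m$. Its conclusion then implies
\begin{equation}\label{eq:tail}
\Pr[|f|\ge2s]\le s^2\,\E f^2 .
\end{equation}
\item Put $M=48m2^m/(\lambda\e)$, $\varphi=\e^2/(25K)$, $N_0=\lceil2M/\varphi\rceil$ and $\delta=\e/(8N_0^2)$.
\item Take $b$ from Theorem~\ref{thm:BMV}, and take $D$ so large that Theorem~\ref{thm:BMV} applies and samples of length $m+k$ are defined and $\gamma$-mixing.
\end{enumerate}

A point $\omega\in\Omega$ consists of a sample $(v_1,\ldots,v_m,u_1,\ldots,u_k)$ and of amplitudes $(\xi_1,\ldots,\xi_k)$. Points of probability zero are discarded. The maximal face and the edges that were used to draw the sample are \emph{not} recorded in $\omega$. Each maximal face gives rise to $(\log n)^{O(1)}$ points, so $|\Omega|\le n(\log n)^{O(1)}$.

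Let $y$ be a real function on the sets of size $j$ that occur as samples of length $j$. Call $y$ \emph{admissible} if the function
\begin{equation}\label{eq:admissible}
V_e\ni v\longmapsto y(S\cup\{v\})
\end{equation}
belongs to $L_e$ whenever $(e,S)$ is a possible value of $(e_1,\{v_2,\ldots,v_j\})$.

Index the coordinates of $\R^R$ by $p\in\{-1,1\}^m$. For $w:\Omega\to\R^R$ and $I\subseteq[m]$ put $\widehat w_I=\sum_pp^Iw_p$, so that
\begin{equation}\label{eq:parseval}
w_p=2^{-m}\sum_Ip^I\widehat w_I,\qquad|w|^2=2^{-m}\sum_I\widehat w_I^{\,2}.
\end{equation}
The subspace $E$ consists of those $w$ for which there are admissible functions $y_{I,J}$ with
\begin{equation}\label{eq:E}
\widehat w_I(\omega)=\sum_{J\subseteq[k],\ |J|\ge r}\xi^J\,y_{I,J}(v_I\cup u_J)\qquad\text{for all }I\subseteq[m]\text{ and }\omega\in\Omega .
\end{equation}
It is the image, under a rational linear map, of the solution space of a rational linear system of polynomial size. A basis can therefore be computed in polynomial time.

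\subsection{The satisfiable case}
By Theorem~\ref{thm:BMV} and Lemma~\ref{lem:local}(1) there is an assignment $z$ of signs to all the variables whose restriction to each $V_e$ lies in $L_e$. Every multiple of $S\mapsto\prod_{v\in S}z(v)$ is admissible. Take $\Psi,\Psi_0$ from Lemma~\ref{lem:boolean}. Let $w^*(\omega)$ have the entry $\Psi(\xi_1z(u_1),\ldots,\xi_kz(u_k))$ in the coordinate $p=(z(v_1),\ldots,z(v_m))$, and zeros elsewhere. Define $w$ in the same way from $\Psi_0$. Then $w^*$ is a signed labeling, and $w$ satisfies~\eqref{eq:E} with $y_{I,J}(S)=c_J\prod_{v\in S}z(v)$. Since $\xi$ is symmetric, $\|w-w^*\|=\|\Psi-\Psi_0\|_2\le\e$.

\subsection{The unsatisfiable case}
Suppose that $w\in E$ satisfies $\|w\|\le1$ and
\begin{equation}\label{eq:heavy}
\Pr\big[\|w(\omega)\|_\infty\ge\e\big]>\e .
\end{equation}
We shall construct labels that violate~\eqref{eq:BMV}.

Draw $\omega$ together with its edges, and independently draw a uniform $i\in[m]$. Let $e=(B,F)$ be the edge from which $v_i$ was drawn, and let $\omega^-$ be $\omega$ with $v_i$ deleted. The edge $e$ has the distribution in~\eqref{eq:BMV}. Given $(i,e,\omega^-)$, the variable $v_i$ has law $\mu_e$. The symbol $\E_I$ will denote the average over the sets $I\subseteq[m]$ that contain $i$.

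\medskip
\noindent{\bf Step 1 (a large coordinate gives a nearly Boolean solution).}
For $q\in\{-1,1\}^{[m]\setminus\{i\}}$ let $w_{q,+}$ and $w_{q,-}$ be the two coordinates of $w(\omega)$ whose indices extend $q$. By~\eqref{eq:parseval}, the sum $w_{q,+}+w_{q,-}$ involves only the $\widehat w_I$ with $i\notin I$. By~\eqref{eq:E} it is therefore a function of $(i,\omega^-)$. Choose $q=q(i,\omega^-)$ to maximize its absolute value, and call the maximum $a$. For this $q$ put
\begin{equation}\label{eq:Y}
Y(v_i)\eqdef w_{q,+}-w_{q,-}=\E_I\big[q^{I\setminus\{i\}}\widehat w_I(\omega)\big].
\end{equation}
For fixed $(i,e,\omega^-)$ we regard $Y$ as a function on $V_e$. By~\eqref{eq:admissible} and~\eqref{eq:E}, $Y\in L_e$.

Call a coordinate of $w(\omega)$ large if its absolute value exceeds $\e/40$. Let $\mathcal B$ be the event that the indices of two large coordinates differ exactly in the $i$th place. Fix $\omega$, and for each $i$ for which $\mathcal B$ occurs choose one such pair. These pairs form a forest, because a cycle in the discrete cube uses each direction an even number of times. Their number is thus at most the number of large coordinates, which is at most $1600|w(\omega)|^2/\e^2$. Hence
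$$
\Pr[\mathcal B]\le\frac{1600}{\e^2m}\le\frac{\e\rho}8 .
$$
Outside $\mathcal B$ we have $||Y(v_i)|-a|\le\e/20$, and $\|w(\omega)\|_\infty\ge\e$ implies $a\ge\e/2$. By~\eqref{eq:heavy} and Markov's inequality, the event
$$
\mathcal G\eqdef\big\{a\ge\e/2\big\}\cap\big\{\Pr[\mathcal B\mid i,e,\omega^-]<\rho\big\}
$$
has probability at least $\e-\e/8-\e/8=3\e/4$. On $\mathcal G$, Lemma~\ref{lem:local}(2) applies to $Y$. Let $\ell$ and $o$ be the accepted label and the sign that it provides.

For $T\in\{B,F\}$, $I\ni i$ and $\alpha,c\in\F$ define
$$
f_{I,T,\alpha,c}(i,\omega^-)\eqdef\E_{\beta\in\F}\Big[(-1)^{\Tr(\beta c)}\,\widehat w_I\big(\omega^-,\,v_i=(T,\alpha,\beta)\big)\Big],
\qquad
Z_T\eqdef\E_I\E_\alpha\sum_{c\in\F}f_{I,T,\alpha,c}^2 .
$$
By Parseval's identity on $\F$, $Z_T$ is the average of $\E_I\widehat w_I^{\,2}$ over $v_i\in V_T$. So the average of $Y^2$ over $V_T$ is at most $Z_T$, by~\eqref{eq:Y}. By~\eqref{eq:parseval} and the definition of $\mu_e$,
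\begin{equation}\label{eq:Z}
\E[Z_B+Z_F]\le3\,\E\big[\E_I\widehat w_I(\omega)^2\big]\le6 .
\end{equation}
Thus the event $\mathcal G'=\mathcal G\cap\{Z_B+Z_F\le K\}$ has probability at least $\e/2$. On $\mathcal G'$, for both $T\in\{B,F\}$,
\begin{equation}\label{eq:correlation}
\E_I\E_\alpha\big|f_{I,T,\alpha,P_{\ell|_T}(\alpha)}\big|\ \ge\ \E_{v\in V_T}\big[o\,Y(v)\,\Enc(\ell|_T)(v)\big]\ \ge\ \frac9{20}\e(1-5\eta)-\sqrt{5\eta K}\ \ge\ \frac{2\e}5 .
\end{equation}
The first inequality follows from~\eqref{eq:Y}. In the second, the exceptional part of $V_T$ was estimated by the Cauchy--Schwarz inequality.

\medskip
\noindent{\bf Step 2 (lists that depend only on the site).}
The label $\ell$ depends on $\omega^-$, and this dependence has to be removed. For a site $T$, ``conditioning on $T$'' will mean conditioning on $B=T$ or on $F=T$, according to the size of $T$. Define
$$
\mathcal L_T\eqdef\Big\{(\alpha,c)\in\F^2:\ \E\big[f_{I,T,\alpha,c}^2\,\big|\,i,T\big]>\lambda\ \text{ for some }i\in I\subseteq[m]\Big\}.
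$$
This set depends only on $w$ and $T$. Since $i$ is independent of $e$, we have $|\mathcal L_T|/|\F|\le m2^{m-1}\lambda^{-1}\E[Z_T\mid T]$. By~\eqref{eq:Z} and the choice of $M$,
\begin{equation}\label{eq:lists}
\Pr\big[|\mathcal L_B|+|\mathcal L_F|>M|\F|\big]\le\frac\e{16}.
\end{equation}

Fix $i$ and $T$. The law of $\omega^-$ given $T$ coincides with its law given $v_i=v$, for any $v\in V_T$. By Definition~\ref{def:mixing}, the variables in $\omega^-$ are therefore $\gamma$-mixing under this conditioning. By~\eqref{eq:E}, $f_{I,T,\alpha,c}$ has the form required in Theorem~\ref{thm:tail}, with $I\setminus\{i\}$ in place of $I$ and
$$
y_J(S)=\E_\beta\Big[(-1)^{\Tr(\beta c)}\,y_{I,J}\big(S\cup\{(T,\alpha,\beta)\}\big)\Big].
$$
Consequently~\eqref{eq:tail} holds for $f_{I,T,\alpha,c}$, conditionally on $i$ and $T$, whenever $(\alpha,c)\notin\mathcal L_T$.

Now let $T$ be either of the random sites $B,F$. Let $f^*_{I,T,\alpha}$ be the maximum of $|f_{I,T,\alpha,c}|$ over those $c$ with $(\alpha,c)\notin\mathcal L_T$, or $0$ if there are none. Put $\Delta_T=\E_I\E_\alpha f^*_{I,T,\alpha}$. If $I$ and $\alpha$ are also chosen at random, then a union bound over $c$ and~\eqref{eq:Z} give
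$$
\Pr\big[f^*_{I,T,\alpha}\ge2s\big]\le s^2\,\E Z_T\le6s^2,\qquad\E\big(f^*_{I,T,\alpha}\big)^2\le\E Z_T\le6 .
$$
By the Cauchy--Schwarz inequality, $\E\Delta_T\le2s+6s$. Hence
\begin{equation}\label{eq:unlisted}
\Pr\Big[\max\{\Delta_B,\Delta_F\}>\frac\e5\Big]\le\frac{80s}\e\le\frac\e8 .
\end{equation}

\medskip
\noindent{\bf Step 3 (decoding).}
Call a label $\ell'$ of a site $T$ a \emph{candidate} if $(\alpha,P_{\ell'}(\alpha))\in\mathcal L_T$ for at least $\varphi|\F|$ values of $\alpha$. If $|\mathcal L_T|\le M|\F|$, then there are fewer than $N_0$ candidates. Indeed, the graphs of $N_0$ candidates would cover at least $(N_0\varphi-N_0^2/\log n)|\F|$ points of $\mathcal L_T$, and this exceeds $M|\F|$ for large $n$.

With probability at least $\e/2-\e/16-\e/8>\e/4$, the event $\mathcal G'$ occurs and the events in~\eqref{eq:lists} and~\eqref{eq:unlisted} do not. In that case, for $T\in\{B,F\}$, the values of $\alpha$ with $(\alpha,P_{\ell|_T}(\alpha))\in\mathcal L_T$ contribute at least $\e/5$ to the left side of~\eqref{eq:correlation}. Since $Z_T\le K$, the Cauchy--Schwarz inequality shows that they form a fraction at least $(\e/5)^2/K=\varphi$ of $\F$. So $\ell$ is an accepted candidate at $F$, its restriction is a candidate at $B$, and each of the two sites has fewer than $N_0$ candidates.

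Give each site, independently, a uniformly random candidate, or an arbitrary label if it has none. The expected value of the probability in~\eqref{eq:BMV} is at least $\e/(4N_0^2)>\delta$. Hence the formula is satisfiable. This completes the proof of Theorem~\ref{thm:main}.\qed

\section{Proof of Theorem~\ref{thm:general}}\label{sec:general}

Let $G$ be a standard Gaussian variable, and put $\nu=\E|G|=\sqrt{2/\pi}$, so that $\frac{11}{6\pi}=\frac{11}{12}\nu^2$. Let $\psi_0,\psi_1,\ldots$ be the orthonormal Hermite polynomials. The following is the one dimensional estimate behind the bound $K_G\ge6\pi/11$.

\begin{theorem}[\cite{SLX}]\label{thm:fiber}
Let $\phi:\R\to\{-1,0,1\}$ be measurable, and let $\beta=\E|G\phi(G)|$. Then
$$
\sum_{j=0}^3\big(\E[\phi(G)\psi_j(G)]\big)^2\le3\nu\beta-\beta^2 .
$$
\end{theorem}

For a function on $Q=\{-1,1\}^R$ let $\Pi_3$ denote the part of degree three of its Walsh expansion. The next lemma adapts the Gaussian argument of~\cite{SLX} to the cube. What matters for us is that only the linear form $X$ has to be spread out. The functions $g$ and $h$ may have influential coordinates.

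\begin{lemma}\label{lem:cube}
Let $a\in\R^R$ be a unit vector, let $X=\langle a,x\rangle$, and let $g,h:Q\to\R$ satisfy $|g|+|h|\le1$. Then
\begin{equation}\label{eq:cube}
\langle g,X\rangle^2-\frac12\|\Pi_3g\|^2+\frac12\|\Pi_3h\|^2\le\frac{11}{12}\nu^2+o(1),
\end{equation}
where $o(1)\to0$ as $\|a\|_\infty\to0$, uniformly in $R$, $g$ and $h$.
\end{lemma}

\begin{proof}
We may assume that $\langle g,X\rangle\ge0$. Put $u=\max\{\nu-\langle g,X\rangle,0\}\in[0,\nu]$. Since $\langle g,X\rangle+\E|hX|\le\E|X|=\nu+o(1)$, we have
\begin{equation}\label{eq:u}
\langle g,X\rangle=\nu-u+o(1),\qquad\E|hX|\le u+o(1).
\end{equation}
On the cube, $X^3-3X=6\sum_{i<j<l}a_ia_ja_lx_ix_jx_l-2\sum_ia_i^3x_i$. The first term has norm at most $\sqrt6$, and the second has norm $o(1)$. Also $\E|X|^3=2\nu+o(1)$. Therefore
\begin{equation}\label{eq:g3}
\sqrt6\,\|\Pi_3g\|\ge\langle g,3X-X^3\rangle-o(1)\ge\nu-3u-o(1).
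\end{equation}

Put $\tau=3\nu-2u$, so that $3\nu\beta-\beta^2\le u^2+\tau\beta$ for all $\beta$. Let $p$ be a polynomial of degree at most three. Apply Theorem~\ref{thm:fiber} to the function $\phi$ that equals $\sign(p(t))$ where $2|p(t)|>\tau|t|$ and vanishes elsewhere. This gives
\begin{equation}\label{eq:dual}
\E\big(2|p(G)|-\tau|G|\big)_+=2\,\E[\phi(G)p(G)]-\tau\beta\le\E\,p(G)^2+u^2 .
\end{equation}
By averaging, \eqref{eq:dual} remains true if the coefficients of $p$ are random and independent of $G$.

Let $q=\Pi_3h$. We claim that
\begin{equation}\label{eq:transfer}
\E\big(2|q|-\tau|X|\big)_+\le\|q\|^2+u^2+o(1).
\end{equation}
The influences $\mathrm{Inf}_j=\|\partial_jq\|^2$ have sum at most $3$. In the pair of multilinear polynomials $(q,X)$, replace one at a time the coordinates $x_j$ with $\mathrm{Inf}_j\le\|a\|_\infty$ by independent standard Gaussians. This preserves $\E q^2$. As in the invariance principle~\cite{MOO}, Taylor's formula and hypercontractivity show that one replacement changes the expectation of a test function with bounded third derivatives by $O(\mathrm{Inf}_j^{3/2}+|a_j|^3)$. These errors add up to $O(\|a\|_\infty^{1/2})$. The function in~\eqref{eq:transfer} is Lipschitz, hence a uniform limit of such test functions, so its expectation changes by $o(1)$.

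At most $3/\|a\|_\infty$ coordinates were not replaced, and their contribution to $X$ has variance at most $3\|a\|_\infty$. Let $G$ be the Gaussian part of $X$, normalized to have variance one. Then $\|X-G\|_2=o(1)$. Moreover, $q$ is now a polynomial of degree at most three in $G$ whose coefficients are independent of $G$. Thus~\eqref{eq:dual} implies~\eqref{eq:transfer}.

Using $|h|\le1$, \eqref{eq:u} and~\eqref{eq:transfer}, we obtain
\begin{equation}\label{eq:h3}
\|q\|^2=2\langle h,q\rangle-\|q\|^2\le\tau\,\E|hX|+\E\big(2|q|-\tau|X|\big)_+-\|q\|^2\le3\nu u-u^2+o(1).
\end{equation}
Write $u=t\nu$. By \eqref{eq:u}, \eqref{eq:g3} and~\eqref{eq:h3}, the left side of~\eqref{eq:cube} is at most
$$
\nu^2\left((1-t)^2-\frac{(1-3t)_+^2}{12}+\frac{3t-t^2}2\right)+o(1).
$$
For $t\le\frac13$ the expression in parentheses equals $\frac{11}{12}-\frac{t^2}4$. For $\frac13\le t\le\frac34$ it equals $1-\frac{t(1-t)}2\le\frac{29}{32}<\frac{11}{12}$. For $t\ge\frac34$ we use $\|q\|\le1$ instead of~\eqref{eq:h3}, and get the bound $\frac{\nu^2}{16}+\frac12+o(1)$, where $\frac{\nu^2}{16}+\frac12<0.54<\frac{11}{12}\nu^2$.
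\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Apply Theorem~\ref{thm:main} with a small $\e$, and define $\Pi$ by~\eqref{eq:Pi}. Let $\Pi_3$ act on functions on $\Omega\times Q$ in the second variable. Let $A$ be the matrix of the form
$$
\mathcal T(f,f')\eqdef\langle\Pi f,f'\rangle-\tfrac12\langle\Pi_3f,f'\rangle .
$$
If the formula is satisfiable, then the function $f^*$ from the proof of Theorem~\ref{thm:body} is linear in $x$, so $\Opt(A)\ge\mathcal T(f^*,f^*)\ge1-\e^2$.

Suppose that it is not. Given $f,f':\Omega\times Q\to\{-1,1\}$, put $g=(f+f')/2$, $h=(f-f')/2$ and $w=P_Eg^{(1)}$. Then $|g|+|h|=1$, $w\in E$ and $\|w\|\le1$. We have
\begin{multline*}
\mathcal T(f,f')=\mathcal T(g,g)-\mathcal T(h,h)\\
\le\E_\omega\Big[2\big\langle g^{(1)}(\omega),w(\omega)\big\rangle-|w(\omega)|^2-\tfrac12\|\Pi_3g(\omega,\cdot)\|^2+\tfrac12\|\Pi_3h(\omega,\cdot)\|^2\Big].
\end{multline*}
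The bracket never exceeds $\frac32$, so the points with $\|w(\omega)\|_\infty\ge\e$ contribute at most $\frac32\e$. If $|w(\omega)|<\sqrt\e$, then the bracket is at most $\frac12+2\sqrt\e$. At each remaining point the unit vector $a=w(\omega)/|w(\omega)|$ satisfies $\|a\|_\infty\le\sqrt\e$. There the first two terms of the bracket add up to at most $\langle g^{(1)}(\omega),a\rangle^2$, and Lemma~\ref{lem:cube} applies. Hence $\Opt(A)\le\frac{11}{6\pi}+o(1)$ as $\e\to0$.
\end{proof}

\end{document}
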